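\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\DeclareMathOperator{\Rc}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\HH}{\mathbb H}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\vep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Immortal Ricci flows on asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized Ricci flow of any metric on the ball which is asymptotic to the hyperbolic metric either becomes singular in finite time or converges exponentially to a hyperbolic metric. No symmetry, smallness or curvature condition is assumed, and the dimension $n\geq3$ is arbitrary. More generally, every immortal asymptotically hyperbolic flow on a spin manifold subconverges to a possibly singular Einstein space with the same conformal infinity. Both results rely on an estimate near infinity which is uniform in time and independent of the interior geometry.
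\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long-time behaviour of the normalized Ricci flow
\begin{equation}\label{NRF}
\partial_t g=-2E,\qquad E=\Rc(g)+(n-1)g,
\end{equation}
starting at an asymptotically hyperbolic (AH) metric which is neither symmetric nor nearly Einstein. The AH stationary points of \eqref{NRF} are the Poincar\'e--Einstein metrics. The basic question is whether the flow finds them.

The convergence theorems for AH metrics known to us are of two kinds. Those of the first kind are perturbative. They include the stability of hyperbolic space \cite{LY,SSS,Ba,B0} and of other Poincar\'e--Einstein metrics \cite{QSW,HJS,KY}. Those of the second kind use symmetry. Bahuaud and Woolgar \cite{BW}, who pose the large data problem, prove convergence for rotationally symmetric metrics with negative tangential curvature. Bahuaud, Guenther, Isenberg and Mazzeo \cite{BGIM} combine the two approaches and obtain convergence in a neighbourhood of each of these symmetric metrics.

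We determine the whole basin of attraction of hyperbolic space: finite-time singularities are the only obstruction to convergence. If the conformal infinity is the round sphere and the flow is immortal, then the manifold is a ball and the flow converges exponentially to a hyperbolic metric (Theorem \ref{round}). For an arbitrary conformal infinity, every immortal flow subconverges to an Einstein space which has that conformal infinity and is smooth away from a set of parabolic codimension four (Theorem \ref{general}). We assume throughout that the manifold is spin, which is no restriction on the ball. We assume no bound on the curvature as $t\to\infty$. The closest analogues are Li's theorem \cite{Li} on immortal asymptotically Euclidean flows with nonnegative scalar curvature, and Bamler's thick-thin decomposition \cite{B3} of immortal flows on closed manifolds.

The main difficulty is particular to the AH setting. Pseudolocality controls the solution only on a collar of the boundary whose width shrinks exponentially in time. A priori, then, the uncontrolled interior could invade the whole end, and the conformal infinity would be lost in the limit. Theorem \ref{collar} states that this never happens. The flow is eventually controlled on a fixed collar, whose width does not even depend on the initial metric. A static form of this difficulty arises in the compactness theory of Poincar\'e--Einstein metrics; see \cite{CG}.

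The proof uses a monotonicity formula for almost Killing spinors. It builds on the arguments of Witten \cite{W} and Min-Oo \cite{MO}, and it may be viewed as a quasi-local form of the exponential decay of mass found by Balehowsky and Woolgar \cite{BaW}. Baldauf and Ozuch \cite{BO} proved a different, weighted, spinorial monotonicity formula for asymptotically Euclidean flows. Our metrics need not have finite mass, so we prescribe the spinors at a finite distance from the edge of the controlled region. Bamler's theory shows that each place where this edge cannot be pushed back carries a definite amount of spinorial energy. Since the energy decays, the edge cannot run off to infinity. This is carried out in Section 2, and the convergence theorems are deduced in Section 3.

\section{A uniform collar for Ricci flow}
Let $\overline M$ be a compact connected spin manifold of dimension $n\geq3$, with interior $M$ and connected boundary $\Sigma$. Let $\hat g$ be a smooth metric on $\Sigma$. We identify a neighbourhood of $\Sigma$ with $\Sigma\times[0,1)\ni(x,y)$ and write $S=\tr E$. Fix a reference metric $b$ on $M$ such that, with all covariant derivatives,
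\begin{equation}\label{ref}
b=y^{-2}(dy^2+\hat g)+O(y^2),\qquad E_b=O(y^{n-1}),\qquad S_b=O(y^n).
\end{equation}
The truncated Fefferman--Graham expansion \cite{FG} has the first two properties. Multiplying it by $1+c(x)y^{n-1}$ changes $S$ by $n(n-1)c\,y^{n-1}+O(y^n)$, so the third can also be arranged. If $\hat g$ is the round metric on $S^{n-1}$, we take $b$ to be hyperbolic near $\Sigma$.

We write $|h|_k=\sum_{j\leq k}|\nabla^jh|$ for the pointwise norm defined by $b$. Two maps are \emph{$\vep$-close in $C^k$} if one is obtained from the other by exponentiating a vector field $X$ with $|X|_k\leq\vep$. A map is \emph{asymptotic to the identity} if it is $o(1)$-close to the identity in $C^1$ as $y\to0$.

A smooth metric $g_0$ is \emph{AH with conformal infinity $[\hat g]$} if $g_0-b\in y^{\nu_0}C^{2,\alpha}$ for some $\nu_0>0$. This includes, in suitable collar coordinates, all smoothly conformally compact AH metrics and the weighted perturbations considered in \cite{BGIM}. A solution is \emph{immortal} if it exists for all $t\geq0$ and has bounded curvature on compact time intervals. Fix exponents
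\[
0<\nu<\min(\nu_0,1),\qquad n-\tfrac32<\mu<n-1 .
\]
Note that $2\mu>n$, and that $\mu>2$ if $n\geq4$.

\begin{theorem}[Uniform collar]\label{collar}
There are constants $y_0,\omega,C>0$, depending on $b,\mu,\nu$ but not on the initial metric, with the following property. Let $g(t)$ be an immortal solution of \eqref{NRF} whose initial metric is AH with conformal infinity $[\hat g]$. Then there is a time $t_*$, and for each $t\geq t_*$ an embedding $\Phi_t:\{y<y_0\}\to M$ asymptotic to the identity, such that
\[
|\Phi_t^*g(t)-b|_5\leq C\big(y^\mu+e^{-\omega(t-t_*)}y^\nu\big).
\]
\end{theorem}

The proof has four steps:
\begin{enumerate}
\item A spinorial energy decays along the flow (Proposition \ref{mono}).
\item Where this energy is small, the flow is almost hyperbolic on large balls (Proposition \ref{rigid}).
\item A controlled collar survives for a fixed time after shrinking by a fixed factor (Lemma \ref{step}). It can be widened wherever the flow is almost hyperbolic (Lemma \ref{widen}).
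\item These facts give a contracting system of inequalities for the energy and the width of the collar.
\end{enumerate}

\subsection{A brief review of limits of Ricci flows}\label{review}
Let $\HH$ be the half-space $\{y>0\}$ with metric $g_\HH=y^{-2}(dx^2+dy^2)$. If $y_i\to0$, then $b$ converges to $g_\HH$ in normal coordinates at $x_i\in\Sigma$, once $(x,y)$ is dilated by $1/y_i$. We call this \emph{blowing up at $(x_i,y_i)$}. Along \eqref{NRF},
\begin{equation}\label{scal}
\partial_tS=\Delta S+2|E|^2-2(n-1)S,\qquad\text{hence}\quad S\geq-Ce^{-2(n-1)t}.
\end{equation}
Equation \eqref{NRF} differs from Ricci flow by a rescaling, so the following results apply to it. All flows are complete with bounded curvature, but the bounds need not be uniform along a sequence. Bamler's results hold in this generality by \cite[Appendix A]{B4}.

\smallskip\noindent
(F1) Let $g_i(s)$, $0\leq s\leq T$, be solutions with $\Phi_i^*g_i(0)\to g_\HH$ in $C^{12}_{\rm loc}$, where the $\Phi_i$ embed an exhaustion of $\HH$. Then $\Phi_i^*g_i(s)\to g_\HH$ in $C^9_{\rm loc}$, uniformly in $s$. On an interval of dimensional length this follows from pseudolocality \cite{P,CTY,Lu}, Shi's estimates and uniqueness \cite{CZ}. The general case follows by repetition.

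\smallskip\noindent
(F2) If a solution is defined on $[t-1,t]$, then $\Vol B_t(p,R)\leq C(n,R)$. A lower bound for $\Vol B_t(p,1)$ gives a lower bound for the Nash entropy at $(p,t)$ at a fixed scale \cite[Theorem 8.1]{B1}.

\smallskip\noindent
(F3) Let $(M_i,g_i(s))$, $|s|\leq1$, be solutions. Let $\Phi_i$ embed an exhaustion of a connected $n$-manifold $U$ in $M_i$, with $\Phi_i^*g_i(s)$ converging to metrics in $C^4_{\rm loc}$, uniformly in $s$. Base the flows at $(\Phi_i(p),1)$ for some $p\in U$. Then a subsequence $\mathbb F$-converges to a metric flow $\mathcal X$ over $(-1,1)$, whose singular set has parabolic codimension at least four. The convergence is smooth on the regular part $\cR$. Each slice $\mathcal X_s$ is the metric completion of the connected Riemannian manifold $\cR_s$. See \cite{B2} and \cite[Theorems 2.3--2.5]{B3}.

The maps $\Phi_i$ subconverge to an embedding of $U$ in $\cR_s$. Indeed, the Harnack inequality bounds the conjugate heat kernels below on compact subsets of $U$, and points with such a bound and with bounded curvature nearby subconverge to regular points \cite[Section 2]{B4}.

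\smallskip\noindent
(F4) A tangent flow at a point of $\mathcal X$ is a shrinking soliton, and the rescalings converge to it smoothly on its regular part \cite{CMZ}. Its slice at time $-1$ is a locally compact length space $X$. This space is the completion of a connected manifold $\cR_X$, and $\dim(X\setminus\cR_X)\leq n-4$. On $\cR_X$ there is a potential $f$ with $\int(4\pi)^{-n/2}e^{-f}=1$. If $\cR_X$ is Ricci flat, then $X$ is a cone, $f$ is proper, and
\[
\nabla^2f=\tfrac12g,\qquad|\nabla f|^2=f-W,
\]
where $W$ is the Nash entropy of the soliton. If $W=0$, the point is regular. See \cite[Theorems 2.6, 2.11, 2.18]{B3}.

\subsection{Monotonicity for almost Killing spinors}
Let $\gamma_1,\dots,\gamma_n$ generate the complex Clifford algebra $\mathbb S$, with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$. We use the spinor bundle associated to $\mathbb S$ acting on itself from the left. It is a sum of ordinary spinor bundles, and each $\gamma_j$ is Hermitian. Repeated indices refer to an orthonormal frame $e_j$ and are summed. Set
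\[
D=\gamma_j\nabla_j,\qquad\hn_j=\nabla_j-\tfrac12\gamma_j .
\]
Thus $D$ is skew-adjoint, and the $\hn$-parallel spinors are imaginary Killing spinors. The Ricci identity and the Lichnerowicz formula read
\begin{gather}
\gamma_j[\hn_j,\hn_k]\phi=\tfrac12E_{kl}\gamma_l\phi,\label{ricci}\\
\|(D\pm\tfrac n2)\phi\|^2=\|D\phi\|^2+\tfrac{n^2}4\|\phi\|^2=\|\nabla\phi\|^2+\tfrac14\int(S+n)|\phi|^2 .\label{lich}
\end{gather}
Here $\|\cdot\|$ is the $L^2$ norm. We write $(\cdot,\cdot)$ for the real $L^2$ inner product.

Suppose that $g$ is complete, has bounded geometry, and satisfies $S\geq-\frac12$. Given a smooth compactly supported spinor-valued $1$-form $A$, define $\psi\in H^1$ and $\Psi$ by
\begin{equation}\label{def}
(D-\tfrac n2)\psi=\gamma_jA_j,\qquad\Psi=\hn\psi-A .
\end{equation}
Then $\gamma_j\Psi_j=0$. The linear map $A\mapsto\Psi$ satisfies
\begin{equation}\label{exact}
\|\Psi\|\leq C_n\|A-\hn\phi\|\quad\text{for every compactly supported }\phi,
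\end{equation}
because it annihilates $\hn\phi$ and is bounded on $L^2$ by \eqref{lich}. We put $(\widehat dA)_{jk}=\hn_jA_k-\hn_kA_j$. Along the flow we use orthonormal frames with $\partial_te_j=E_{jk}e_k$. A dot denotes the time derivative of components in such a frame.

\begin{prop}\label{mono}
Let $g(t)$ solve \eqref{NRF}, with bounded geometry on compact time intervals and with $S\geq-\frac12$. If $A(t)$ is smooth and has fixed compact support, then
\[
\frac d{dt}\|\Psi\|^2\leq-\frac12\|\Psi\|^2+C_n\int\big(|\widehat dA|^2+|\dot A|^2+|E|^2|A|^2\big).
\]
\end{prop}

\begin{proof}
The isomorphisms $D-\frac n2:H^{k+1}\to H^k$ depend smoothly on $t$. Hence $\psi$ and $\dot\psi$ lie in every $H^k$, which justifies the integrations by parts below. Put $\Theta_k=E_{kl}\gamma_l\psi$ and $f_k=\gamma_j(\widehat dA)_{jk}$, and note that $\gamma_k\Theta_k=S\psi$.

Contract $\hn_j\Psi_k-\hn_k\Psi_j$ with $\gamma_j$, using \eqref{ricci} and $\gamma_j\Psi_j=0$. Then contract the result with $\gamma_k$. This gives
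\begin{equation}\label{ell}
D\Psi_k=\tfrac{n-2}2\Psi_k+\tfrac12\Theta_k-f_k,\qquad2\nabla_k\Psi_k=\tfrac12S\psi-\gamma_kf_k .
\end{equation}
Since $(\Psi,D\Psi)=0$, the first identity implies
\begin{equation}\label{poh}
(\Psi,\Theta)=-(n-2)\|\Psi\|^2+2(\Psi,f).
\end{equation}

By the formula for the variation of the spin connection \cite{BG},
\[
\dot\Psi_i=\hn_i\dot\psi+E_{ij}\nabla_j\psi+\tfrac12\nabla_jE_{ik}(\gamma_j\gamma_k-\delta_{jk})\psi-\dot A_i .
\]
We have $\nabla_jE_{ij}=\frac12\nabla_iS$ and
\[
(\nabla_jE_{ik})\gamma_j\gamma_k\psi=D\Theta_i-2E_{ij}\nabla_j\psi+E_{ik}\gamma_kD\psi .
\]
Set $\zeta=\dot\psi-\frac14S\psi$ and $r_i=\frac12E_{ik}\gamma_k\gamma_lA_l+\frac14SA_i-\dot A_i$. Using \eqref{def}, we obtain
\begin{equation}\label{par}
\dot\Psi_i=\hn_i\zeta+\tfrac12(D+\tfrac n2)\Theta_i+\tfrac14S\Psi_i+r_i .
\end{equation}
Contraction with $\gamma_i$ yields
\[
(D-\tfrac n2)(\zeta-\tfrac12S\psi)=-\nabla_i\Theta_i-\gamma_ir_i .
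\]
By \eqref{lich}, $\nabla(D+\frac n2)^{-1}$ has norm at most $1$ on $L^2$. Taking adjoints gives
\begin{equation}\label{zeta}
\|\zeta-\tfrac12S\psi\|\leq\|\Theta\|+C_n\|r\|.
\end{equation}

Now pair \eqref{par} with $\Psi$, and use \eqref{ell}, \eqref{poh} and $\partial_t\,dv=-S\,dv$. The result is
\begin{align*}
\frac d{dt}\|\Psi\|^2={}&-(n-2)\|\Psi\|^2-\tfrac12\int S|\Psi|^2-\tfrac12\|\Theta\|^2-\tfrac12(S\psi,\zeta)\\
&+(\gamma_kf_k,\zeta)+(f,\Theta)+2(\Psi,f+r).
\end{align*}
The first two terms sum to at most $-\frac34\|\Psi\|^2$. By \eqref{zeta} and $\|S\psi\|\leq\sqrt n\|\Theta\|$, the next two sum to at most
\[
-\tfrac12\|\Theta\|^2-\tfrac14\|S\psi\|^2+\tfrac12\|S\psi\|\|\Theta\|+C_n\|\Theta\|\|r\|\leq-\tfrac14\|\Theta\|^2+C_n\|\Theta\|\|r\|.
\]
Since $\|\zeta\|\leq C_n(\|\Theta\|+\|r\|)$, Young's inequality handles the remaining terms.
\end{proof}

\subsection{Rigidity when the energy vanishes}
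We work with finite tuples of spinors, and sum squared norms over the tuple. Spinors for nearby metrics are identified by the positive symmetric isometry between the two metrics \cite{BG}.

Let $\mathbb S^-=\ker(\gamma_n+1)$. An even element $u$ of the Clifford algebra which annihilates $\mathbb S^-$ is zero, as one sees from the even part of $u(1-\gamma_n)=0$. Let $\varphi$ be a tuple which spans $\mathbb S^-$. In the frame $(y\partial_{x_1},\dots,y\partial_{x_{n-1}},y\partial_y)$, the spin connection of $\HH$ is
\begin{equation}\label{conn}
\nabla_j=e_j-\tfrac12\gamma_j\gamma_n\quad(j<n),\qquad\nabla_n=e_n .
\end{equation}
Hence $\hn(y^{-1/2}\varphi)=0$. Let $Q=\{|x|<r,\ 0<y<r\}\subset\HH$ and fix $p\in Q$.

\begin{prop}\label{rigid}
Let $(M_i,g_i(s),\Phi_i)$ be as in {\rm(F3)}, with $M_i$ spin and $U=Q$, and put $p_i=\Phi_i(p)$. Assume that the limit metrics on $Q$ satisfy $|g_\infty(s)-g_\HH|\leq\min(\frac12,Cy)$. Suppose that there are tuples of spinor fields $\psi_i(s)$ on $M_i$ and a constant $K$ such that
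\[
\int_{-1}^1\int_{B_s(p_i,R)}|\hn\psi_i|^2\to0,\qquad\limsup_{i\to\infty}\int_{-1}^1\int_{Q'}|\psi_i-y^{-1/2}\varphi|^2\leq K
\]
for every $R$ and every compact $Q'\subset Q$. Then $(M_i,g_i(0),p_i)$ subconverges smoothly to a complete hyperbolic manifold.
\end{prop}

\begin{proof}
Call a tuple of spinors at a point \emph{standard} if it equals $c\varphi$ in some spin frame, with $c>0$. By the remark on even elements, that frame is unique.

The connection $\hn$ takes values in the Lie algebra $\mathfrak{spin}(n,1)$ spanned by the $\gamma_j$ and the $\gamma_j\gamma_k$, $j\neq k$. Its Iwasawa decomposition has summands $\mathfrak{spin}(n)$, $\mathbb R\gamma_n$, and the span of the $\gamma_j(1+\gamma_n)$, $j<n$. The second summand scales $\varphi$ and the third annihilates it. By the Iwasawa decomposition of the group, $\hn$-parallel transport preserves standard tuples.

A $\hn$-parallel field of standard tuples therefore determines a global frame. Write $\nabla_j=e_j+\Gamma_j$ in this frame. The parallel condition becomes
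\[
\big(e_j(\log c)+\Gamma_j+\tfrac12\gamma_j\gamma_n\big)\varphi=0,
\]
which forces \eqref{conn}. So the metric is hyperbolic, and the frame satisfies $|\nabla e_j|\leq C_n$.

Pass to a limit $\mathcal X$ as in (F3). By Fatou's lemma, for almost every $s$ there is a further subsequence along which both hypotheses hold on the slice at time $s$, with a different $K$. Since $\cR_s$ is connected, the Poincar\'e inequality shows that $\psi_i(s)$ subconverges in $H^1_{\rm loc}(\cR_s)$ to a $\hn$-parallel tuple $\psi$. (A compact domain has finitely many spin structures, so we may assume that the induced ones stabilize.) Moreover $\xi=\psi-y^{-1/2}\varphi\in L^2(Q)$.

On almost every vertical line, $\int|\xi|^2y^{-n}\,dy<\infty$. Thus $|\xi|=o(y^{1/2})$ along a sequence of heights tending to $0$. Parallel transport for $\hn$ along a curve of length $l$ has norm at most $e^{l/2}$, so transport from height $y$ to a fixed height has norm $O(y^{-1/2})$. It follows that the value of $\psi$ at the fixed height is a limit of standard tuples, and hence is standard or zero. It is not zero, because $y^{-1/2}\notin L^2(Q)$. Therefore, for almost every $s$, $\cR_s$ is hyperbolic and has a global frame with bounded covariant derivative.

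Consider any tangent flow of $\mathcal X$. By (F4), $\cR_X$ is flat and has a parallel orthonormal frame $e_j$. The map $\pi=(2e_j(f))_{j=1}^n$ is a local isometry $\cR_X\to\mathbb R^n$ with $|\pi|^2=4(f-W)$. It extends to a proper Lipschitz map on $X$. The set $Z=\pi(X\setminus\cR_X)$ is closed and has dimension at most $n-4$. Consequently $\mathbb R^n\setminus Z$ is simply connected, and $X\setminus\pi^{-1}(Z)$ is a connected cover of it. This cover has one sheet, so $1=\int(4\pi)^{-n/2}e^{-f}=e^{-W}$.

Hence every point of $\mathcal X$ is regular. The slice $\cR_0=\mathcal X_0$ is complete and hyperbolic, and the convergence to it is smooth.
\end{proof}

\subsection{Evolving and widening a collar}
A \emph{width} is a $1$-Lipschitz function $\delta:\Sigma\to(0,\frac12]$. For $0\leq a\leq1$ set
\[
\Omega(\delta)=\{0<y<\delta(x)\},\qquad w=(y/\delta)^\mu+ay^\nu .
\]
A \emph{$(\delta,a)$-chart} for $g$ is an embedding $\Phi:\Omega(\delta)\to M$, asymptotic to the identity, such that $|\Phi^*g-b|_{12}\leq w$. The function $\log(y/\delta)$ is uniformly Lipschitz for $b$ on $\Omega(\delta)$. Mollifying it produces cutoff functions with uniformly bounded derivatives. It also produces a smooth function $\tilde w$, comparable to $w$, with $|\tilde w|_2\leq C\tilde w$.

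The linearization of the Ricci--DeTurck flow at $g_\HH$ is $\partial_sh=-Lh$, where $Lh=\nabla^*\nabla h-2h+2(\tr h)g_\HH$. Estimates of the following kind are known \cite{B0,BGIM}. We include a short proof.

\begin{lemma}\label{kernel}
If $0<\sigma<n-1$, then the kernel $k_s$ of $e^{-sL}$ satisfies
\[
\int_\HH|k_s(p,q)|\,y(q)^\sigma\,dq\leq Ce^{-cs}y(p)^\sigma\qquad(s\geq1),
\]
where $C,c>0$ depend only on $n$ and $\sigma$.
\end{lemma}

\begin{proof}
We have $L\geq(n-1)^2/4$ on $L^2$. On trace-free tensors this is Delay's theorem \cite{De}. On multiples of the metric, $L=-\Delta+2(n-1)$.

Let $\rho=d(p,\cdot)$ and $0<\beta<\frac{n-1}2$. Start the weighted energy estimate at time $1$, where the Gaussian bound applies. It gives
\[
\|e^{\beta\rho}k_s(p,\cdot)\|\leq Ce^{-((n-1)^2/4-\beta^2)s}.
\]
The norm $|k_s(p,q)|$ depends only on $\rho$. The mean of $(y/y(p))^\sigma$ over the sphere of radius $\rho$ is a spherical function, bounded by $C(1+\rho)e^{-\sigma'\rho}$ with $\sigma'=\min(\sigma,n-1-\sigma)$. Choose $\beta>\frac{n-1}2-\sigma'$ and apply the Cauchy--Schwarz inequality.
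\end{proof}

From now on $g(t)$ is as in Theorem \ref{collar}. The constants in the rest of this section do not depend on the solution.

\begin{lemma}\label{step}
Given $\theta>0$, there are $T\geq10$, $\lambda_0\in(0,\frac12)$ and $C$ such that the following hold on $\Omega(\lambda_0\delta)$, for any $(\delta,a)$-chart $\Phi$ for $g(t)$.
\begin{enumerate}
\item[(i)] $|\Phi^*g(t+s)-b|_5\leq Cw\leq10^{-2}$ for $0\leq s\leq T+2$.
\item[(ii)] There is an embedding $G$, which is $Cw$-close to the identity in $C^5$, such that $\Phi'=\Phi\circ G$ satisfies $|\Phi'^*g(t+T)-b|_{16}\leq\theta w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $T$ for the moment. By (F1), for each $\vep>0$ there is $\lambda'>0$ such that $|\Phi^*g(t+s)-b|_9\leq\vep$ on $\Omega(4\lambda'\delta)$ for $s\leq T+2$. Cutting off this difference gives metrics $\tilde g(s)$ on $M$ which are $C\vep$-close to $b$ and equal $\Phi^*g(t+s)$ on $\Omega(2\lambda'\delta)$.

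The identity is a stationary solution of the harmonic map heat flow from $(M,b)$ to itself. If $\vep$ is small, the implicit function theorem in parabolic H\"older spaces gives a solution $F_s:(M,\tilde g(s))\to(M,b)$ on $[0,T+2]$ with $F_0=\mathrm{id}$. It is $C\vep$-close to the identity in $C^7$, so it consists of diffeomorphisms.

On $\Omega(\lambda'\delta)$, the metric $\mathfrak g=(F_s)_*\tilde g=b+h$ solves the Ricci--DeTurck flow with background $b$. Since $h$ is small and $|E_b|\leq Cw$,
\[
\partial_s|h|^2\leq\mathfrak g^{ij}\nabla_i\nabla_j|h|^2+C(|h|^2+w^2).
\]
We have $|h|\leq w$ initially, and $|h|\leq Cw$ where $y=\lambda'\delta$. The maximum principle for bounded functions, with barrier $Ce^{Cs}\tilde w^2$, gives $|h|\leq Cw$. Schauder estimates then give $|h|_{10}\leq Cw$ on $\Omega(\lambda'\delta/2)$, with similar bounds of all orders when $s\geq1$. The maps $F_s$ are generated by the DeTurck vector field, which is therefore $O(w)$ in $C^9$. This proves (i) for small $\lambda_0$, and also the assertion about $G=F_T^{-1}$.

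Suppose that the inequality in (ii) fails for every $\lambda_0$. Then there are tensors $h_i$ and weights $w_i$ as above, and points $q_i$ at which $y/\delta_i\to0$, with $|h_i(T)|_{16}>\theta w_i$ at $q_i$. Blow up at $q_i$ and divide by $w_i(q_i)$, which tends to $0$. The weights subconverge to
\[
w_\infty=\tau y^\mu+(1-\tau)y^\nu,\qquad0\leq\tau\leq1.
\]
The source term $E_b$ disappears in the limit because $\mu<n-1$. We obtain a solution of $\partial_sh=-Lh$ on $\HH$ with $|h|\leq Cw_\infty$, $|h(0)|\leq w_\infty$, and $|h(T)|_{16}\geq\theta$ at the point $(0,1)$.

This solution grows at most exponentially, so it is given by the heat kernel. Lemma \ref{kernel} and interior estimates give $\theta\leq C_0e^{-cT}$, where $C_0$ and $c$ depend only on $n,\mu,\nu$. This is false if $T$ was chosen large.
\end{proof}

\begin{lemma}\label{korn}
For $m\geq2$ there are $\theta_0,C_1>0$, depending only on $n,\mu,m$, with the following property. Let $F$ embed $\{y<r\}\subset\HH$ in a complete connected hyperbolic $n$-manifold $Y$, with
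\[
|F^*g_Y-g_\HH|_m\leq\theta y^\mu,\qquad\theta r^\mu\leq\theta_0 .
\]
Then there is a unique isometry $\iota:\HH\to Y$ which is $C_1\theta y^\mu$-close to $F$ in $C^m$ on $\{y<r/10\}$. The image of $F$ contains the complement of a horoball.
\end{lemma}

\begin{proof}
First let $Y=\HH$. The Hessian of $F$ is the difference of the Levi-Civita connections of $F^*g_Y$ and $g_\HH$. So on the ball of radius $2$ about $(x,y)$, where $y\leq r/10$, the map $F$ is $C\theta y^\mu$-close in $C^m$ to an isometry $\iota_{x,y}$.

Killing fields grow at most like $e^d$. Hence an isometry which moves a unit ball by a small amount $\vep$ moves points at distance $d$ by at most $C\vep e^d$. Since $\mu>1$, the isometries $\iota_{x,ye^{-j}}$ converge as $j\to\infty$. The limit $\iota_x$ is $C\theta y^\mu$-close to $F$ on the ball about $(x,y)$, for every $y\leq r/10$.

If $|x-x'|=y$, it follows that $\iota_x^{-1}\iota_{x'}$ moves the unit ball about $(x,y)$ by $O(y^\mu)$. Thus $x\mapsto\iota_x$ is locally H\"older with exponent $\mu-1$. For $n\geq4$ this exponent exceeds $1$, so $\iota_x$ is constant.

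For $n=3$, the same estimate shows that the boundary map $f(x)=\iota_x(x)\in S^2$ satisfies
\[
f(x')=\iota_x(x')+O(|x-x'|^{1+\mu}).
\]
Up to orientation, $f$ is therefore meromorphic on $\mathbb C$, and it has the same $2$-jet at $x$ as $\iota_x$. If $f(x)=f(x')$, then the images under $F$ of the unit neighbourhoods of the two vertical lines meet at arbitrarily small heights, so $x=x'$. An injective meromorphic function on $\mathbb C$ is a M\"obius map. Hence $\iota_x=f$ for all $x$.

This gives $\iota$, which is determined by its boundary values. The image of $F$ contains $\iota(\{y<r/20\})$. For general $Y$, apply this to a lift of $F$ to $\HH$. Any two complements of horoballs meet and $F$ is injective, so the deck group is trivial.
\end{proof}

With notation as in Lemma \ref{step}, put $\lambda_1=\lambda_0/100$ and $p_x=\Phi(x,\lambda_1\delta(x))$. Given $R$, call $x\in\Sigma$ \emph{good} if, on $B_{t+T}(p_x,R)$, the curvature tensor of $g(t+T)$ is within $1/R$ in $C^{16}$ of the tensor of constant curvature $-1$. Call $x$ \emph{bad} otherwise.

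\begin{lemma}\label{widen}
Given $N\geq1$, one can choose $\theta$, and hence $T$ and $\lambda_0$, and then $\ell\in(0,\frac1{10})$, $R$ and $\bar\delta>0$, so that the following holds. Let $\Phi$ be a $(\delta,a)$-chart for $g(t)$, where $\delta\leq\bar\delta$ is $\ell$-Lipschitz. Let $\delta'$ be a width with $\lambda_1\delta\leq\delta'\leq N\delta$, and with $\delta'=\lambda_1\delta$ at all bad points. Then $g(t+T)$ has a $(\delta',a/2)$-chart which equals $\Phi'$ on $\Omega(\lambda_1\delta)$.
\end{lemma}

\begin{proof}
Take $\theta\leq\theta_0$, for $m=15$. We argue along a sequence with $\ell,1/R,\bar\delta\to0$. Blow up at $(x,\delta(x))$, where $x$ is good. The manifolds $(M,g(t+T),p_x)$ subconverge to a complete hyperbolic manifold. The maps $\Phi'$ subconverge to an embedding as in Lemma \ref{korn}, with $r=\lambda_0$.

So each good $x$ has an embedding $\iota_x$ of a ball about $(x,\delta(x))$ into $M$, with the following properties. The radius of the ball tends to infinity, and $|\iota_x^*g(t+T)-b|_{12}=o(1)$. Where $y<\lambda_0\delta/10$, the map $\iota_x$ is $(C_1\theta(y/\delta)^\mu+o(1))$-close to $\Phi'$ in $C^{14}$. By the uniqueness in Lemma \ref{korn}, two such maps whose centres are a bounded distance apart are $o(1)$-close on bounded sets.

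Let $P=\{(x,y):x\text{ good},\ \lambda_1\delta\leq y\leq N\delta\}$. Take the centre of mass of the $\iota_x$ with respect to a uniform partition of unity near $P$. This gives a single map $\iota$ which is locally $o(1)$-close to each of them.

Every point of $\Omega(\delta')$ with $y\geq\lambda_1\delta$ lies in $P$. Define $\Phi''$ on $\Omega(\delta')$ to be $\Phi'$ where $y\leq2\lambda_1\delta$ and $\iota$ where $y\geq8\lambda_1\delta$. In between, interpolate along geodesics using a cutoff. Then
\[
|\Phi''^*g(t+T)-b|_{12}\leq\begin{cases}\theta w,&y\leq2\lambda_1\delta,\\ C_2\theta(y/\delta)^\mu+o(1),&y\geq2\lambda_1\delta,\end{cases}
\]
where $C_2\geq1$ is independent of $\theta$ and $\lambda_0$. If $2C_2\theta\leq N^{-\mu}$, this eventually gives the required bound.

It remains to check injectivity. Suppose that $\Phi''(p)=\Phi''(q)$ with $p\neq q$ along our sequence. We may assume that $p\in P$. The distance $d_b(p,q)$ cannot stay bounded, since on bounded neighbourhoods of $p$ the map $\Phi''$ is $C\theta$-close in $C^1$ to an almost isometric embedding.

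So suppose that $d_b(p,q)\to\infty$. Move $p$ and $q$ a bounded distance down their vertical lines into $\Omega(\lambda_1\delta)$, and blow up at the two new points. Their images stay a bounded distance apart. Thus $\Phi'$ converges to two embeddings as in Lemma \ref{korn} into the same copy of $\HH$. These have disjoint images, because $\Phi'$ is injective. This is impossible, since each image contains the complement of a horoball.
\end{proof}

\subsection{Proof of the collar estimate}
We measure the narrowness of a collar by
\[
\cB(\delta)=\int_\Sigma\delta^{-n}\,dv_{\hat g}.
\]
This controls the integral of $|y^{-1/2}\varphi|^2$ over a layer $\delta\leq y\leq2\delta$. Since $\delta$ is $1$-Lipschitz and $\dim\Sigma=n-1$,
\begin{equation}\label{cone}
\cB(\delta)\geq\frac{c_\Sigma}{\min\delta},\qquad\int_\Sigma\big(r+\ell\,d(x,z)\big)^{-n}dx\leq\frac{C_\Sigma\,\ell^{1-n}}r .
\end{equation}

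\begin{proof}[Proof of Theorem \ref{collar}]
\emph{Choice of $N$.} For an $\ell$-Lipschitz width $\delta\leq\ell$, put
\[
\delta^{(N)}(x)=\inf_z\big(N\delta(z)+\ell\,d(x,z)\big).
\]
Take a maximal disjoint family of balls $B(z_i,\delta(z_i)/(10\ell))$. Each $z\in\Sigma$ satisfies $\ell\,d(z,z_i)\leq\frac29\delta(z_i)$ for some $i$. Hence $\delta^{(N)}\geq\min_i\big(\frac N2\delta(z_i)+\ell\,d(\cdot,z_i)\big)$. On the other hand, $\cB(\delta)\geq c\,\ell^{1-n}\sum1/\delta(z_i)$. By \eqref{cone} we can fix $N$, depending only on $(\Sigma,\hat g)$, so that
\begin{equation}\label{quarter}
\cB(\delta^{(N)})\leq\tfrac14\cB(\delta).
\end{equation}

Now fix $\theta,T,\lambda_0,\ell,R,\bar\delta$ by Lemma \ref{widen}. We will choose further constants $K$, $c_0$, $\lambda\leq\lambda_1/(4N)$ and $\delta_*\leq\min(\bar\delta,\ell)$, in this order. Constants denoted by $C$ are independent of these four. Put
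\[
\eta=\lambda^{-n}(\lambda^\mu+\delta_*^\nu)^2 .
\]
Since $2\mu>n$, we can make $\eta$ as small as we wish by choosing $\lambda$ and then $\delta_*$. We assume that $\eta\leq1$.

\smallskip
\emph{The charts.} For a short time, the Ricci--DeTurck flow with background $b$ preserves the decay $y^{\nu_0}$, by the maximum principle used in Lemma \ref{step}. Interior estimates then give a $(\delta,1)$-chart at some positive time, with $\delta$ a small constant. Apply Lemma \ref{step} finitely many times and use \eqref{scal}. We obtain a time $t_0$ after which $S\geq-\frac12$, and a $(\delta_0,1)$-chart $\Phi_0$ for $g(t_0)$ with constant width $\delta_0\leq\delta_*$.

Let $t_j=t_0+jT$. Given a $(\delta_j,2^{-j})$-chart $\Phi_j$ for $g(t_j)$, where $\delta_j\leq\delta_*$ is $\ell$-Lipschitz, define
\begin{equation}\label{new}
\delta_{j+1}=\min\Big\{\delta_*,\ \delta_j^{(N)},\ \inf_{z\ \mathrm{bad}}\big(\lambda_1\delta_j(z)+\ell\,d(\cdot,z)\big)\Big\}.
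\end{equation}
This function is $\ell$-Lipschitz and satisfies the hypotheses on $\delta'$ in Lemma \ref{widen}. That lemma supplies $\Phi_{j+1}$. Put $\cB_j=\cB(\delta_j)$. Our goal is to bound this sequence.

\smallskip
\emph{The energy.} Choose a finite tuple $\varphi(x)$ of smooth sections of the bundle $\ker(\gamma_n+1)$ over $\Sigma$ which spans every fibre. Here $\gamma_n$ corresponds to the $y$ direction. Set $\kappa=y^{-1/2}\varphi(x)$. By the computation \eqref{conn}, $|\hn\kappa|\leq Cy^{1/2}$ for the metric $y^{-2}(dy^2+\hat g)$.

Transplant $\kappa$ to $(M,g(t))$ by $\Phi_j$, using the lift to spinors which tends to the identity at infinity. Call the result $\kappa_j$. For $t_j\leq t\leq t_{j+1}+1$, Lemma \ref{step}(i) gives
\begin{equation}\label{kappa}
|\hn\kappa_j|+|\dot\kappa_j|+|E||\kappa_j|\leq C\big((y/\delta_j)^\mu+\delta_*^\nu\big)y^{-1/2}\quad\text{on }\Omega(\lambda_0\delta_j).
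\end{equation}
Let $\chi_j$ be a smooth cutoff with $|d\chi_j|\leq C$, equal to $0$ for $y\leq\lambda\delta_j$ and to $1$ for $y\geq2\lambda\delta_j$. Apply \eqref{def} on $M$ to the compactly supported form
\[
A^{(j)}=d\chi_j\otimes\kappa_j .
\]
Write $\cE_j(t)=\|\Psi(t)\|^2$ and $\cE_j=\cE_j(t_j)$.

We have $\widehat dA^{(j)}=-d\chi_j\wedge\hn\kappa_j$. Over any region where $y$ is comparable to $\lambda\delta_j$, the square of the right side of \eqref{kappa} has integral at most $C\eta\cB_j$. Proposition \ref{mono} therefore gives
\begin{equation}\label{Et}
\cE_j(t)\leq e^{-(t-t_j)/2}\cE_j+C\eta\cB_j,\qquad t_j\leq t\leq t_{j+1}+1 .
\end{equation}

On $\Omega(\lambda_1\delta_j)$ we have $\Phi_{j+1}=\Phi_j\circ G$, with $G$ as in Lemma \ref{step}(ii). So at time $t_{j+1}$, the difference $\kappa_{j+1}-\kappa_j$ obeys the bound in \eqref{kappa} there. Regard the cutoffs as functions on $M$, equal to $1$ in the interior. Then
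\[
A^{(j+1)}-A^{(j)}-\hn\big((\chi_{j+1}-\chi_j)\kappa_j\big)=d\chi_{j+1}\otimes(\kappa_{j+1}-\kappa_j)-(\chi_{j+1}-\chi_j)\hn\kappa_j .
\]
The right side is supported where $y$ is comparable to $\lambda\delta_j$. By \eqref{exact}, \eqref{Et} and $T\geq10$,
\begin{equation}\label{Erec}
\cE_{j+1}\leq2\cE_j(t_{j+1})+C\eta\cB_j\leq\tfrac12\cE_j+C\eta\cB_j .
\end{equation}

\smallskip
\emph{The spinors stay close to $\kappa_j$.} On $\Omega(\lambda_0\delta_j)$ put $\xi=\psi-\chi_j\kappa_j$. Then $\xi\in L^2$ and $\hn\xi=\Psi-\chi_j\hn\kappa_j$. For a function $u\in L^2((0,r),y^{-n}dy)$, integration by parts gives the Hardy inequality
\[
\|u\|\leq\tfrac2{n-1}\|yu'\|\leq\|yu'\|.
\]
No condition is needed at $y=r$, where the boundary term has a favourable sign.

Apply this to $|\xi|$ on vertical lines, and use $|d|\xi||\leq|\hn\xi|+\frac12|\xi|$. We may assume that $\lambda_0$ is so small that the metric here is close to $y^{-2}(dy^2+\hat g)$. Then $\|\xi\|\leq\frac32(\|\hn\xi\|+\frac12\|\xi\|)$. By \eqref{kappa} and $2\mu>n$, we have $\|\chi_j\hn\kappa_j\|^2\leq C(1+\eta)\cB_j$. Hence, for $t_j\leq t\leq t_{j+1}+1$,
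\begin{equation}\label{hardy}
\int_{\Omega(\lambda_0\delta_j)}|\xi|^2\leq C(\cE_j+\cB_j).
\end{equation}

\smallskip
\emph{Bad points carry energy.} Let $I=[t_{j+1}-1,t_{j+1}+1]$ and $r=\lambda_0/2$. For $z\in\Sigma$ let $Q_z=B(z,r\delta_j(z))\times(0,r\delta_j(z))$. We claim that for each $K$ there is $c_0>0$ such that, if $\lambda,\delta_*\leq c_0$, then $z$ is good whenever
\begin{equation}\label{crit}
\int_I\int_{Q_z}|\xi|^2\leq\frac K{\delta_j(z)}\qquad\text{and}\qquad\int_I\int_{B_t(p_z,1/c_0)}|\Psi|^2\leq\frac{c_0}{\delta_j(z)} .
\end{equation}
Otherwise take counterexamples with $c_0\to0$. Blow up at $(z,\delta_j(z))$ and multiply the spinors by $\delta_j(z)^{1/2}$. Then $\chi_j\kappa_j$ subconverges on compact subsets of $Q$ to $y^{-1/2}\varphi$, where $\varphi$ spans $\mathbb S^-$.

A path from $p_z$ to the support of $A^{(j)}$ must cross the region $2\lambda\leq y/\delta_j\leq\lambda_1$, so its length tends to infinity. Thus $\hn\psi=\Psi$ on any fixed ball about $p_z$, far enough along the sequence. By Lemma \ref{step}(i) and \eqref{crit}, Proposition \ref{rigid} applies. It shows that $z$ is good along a subsequence, which proves the claim.

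Now take a maximal disjoint family of balls $B(z_i,\delta_j(z_i))$ with bad centres. Every bad point lies within $3\delta_j(z_i)$ of some $z_i$. So the last function in \eqref{new} is at least $C^{-1}\min_i(\delta_j(z_i)+d(\cdot,z_i))$. By \eqref{cone} and \eqref{quarter},
\[
\cB_{j+1}\leq C\delta_*^{-n}+\tfrac14\cB_j+C\sum_i\frac1{\delta_j(z_i)} .
\]
The boxes $Q_{z_i}$ are disjoint, and the image of each contains a subset of $B_t(p_{z_i},1)$ of definite volume. By (F2), the balls $B_t(p_{z_i},1/c_0)$ have overlap bounded in terms of $c_0$. Each $z_i$ violates one of the conditions \eqref{crit}. So \eqref{hardy} and \eqref{Et} give
\[
\sum_i\frac1{\delta_j(z_i)}\leq\frac CK(\cE_j+\cB_j)+C(c_0)(\cE_j+\eta\cB_j).
\]

\smallskip
\emph{Conclusion.} Choose $K$ large, which fixes $c_0$. For all sufficiently small $\eta$ we obtain
\[
\cB_{j+1}\leq\tfrac12\cB_j+C_3\cE_j+C\delta_*^{-n},
\]
with $C_3$ independent of $\lambda$ and $\delta_*$. Combine this with \eqref{Erec}, and fix $\lambda$ and $\delta_*$ so that $\eta$ is small compared with $1/C_3$. Then
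\[
\cB_{j+1}+4C_3\cE_{j+1}\leq\tfrac34\big(\cB_j+4C_3\cE_j\big)+C\delta_*^{-n}.
\]
Hence $\limsup\cB_j$ is bounded by a constant independent of the solution. By \eqref{cone} there is $y_0>0$, also independent of the solution, such that $\lambda_1\delta_j\geq2y_0$ for all large $j$. Set $\Phi_t=\Phi_j$ for $t_j\leq t<t_{j+1}$, and $\omega=T^{-1}\log2$. The theorem now follows from Lemma \ref{step}(i).
\end{proof}

\section{Applications to the convergence of immortal solutions}
We keep the charts $\Phi_j$ constructed above and put $\Omega=\{y<y_0\}$. Constants may now depend on the solution. Redefine $w=y^\mu+e^{-\omega t}y^\nu$. For large $j$, the construction gives on $\Omega$
\begin{equation}\label{sum}
|\Phi_j^*g(t)-b|_5\leq Cw\quad(t_j\leq t\leq t_{j+1}+2),\qquad\Phi_{j+1}=\Phi_j\circ\exp X_j,\quad|X_j|_5\leq Cw .
\end{equation}

We begin with round conformal infinity. Here we need the local stability of hyperbolic space, in the form stated in \cite[Theorem 3.1 and Corollary 3.3]{BGIM}. On the Poincar\'e ball, let $C^{2,\alpha}_\nu$ be the H\"older space weighted by the $\nu$-th power of a defining function.

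\begin{theorem}\label{stab}
Let $0<\nu<n-1$. If $\|g-g_\HH\|_{C^{2,\alpha}_\nu}$ is sufficiently small, then the normalized Ricci--DeTurck flow starting at $g$ exists for all time and converges exponentially to $g_\HH$ in this norm.
\end{theorem}

In that case $E$ and its covariant derivatives decay exponentially. So the ungauged flow converges exponentially in every $C^k$ to a metric isometric to $g_\HH$. We now show that every immortal solution enters this neighbourhood, up to a diffeomorphism.

\begin{theorem}\label{round}
Let $M^n$, $n\geq3$, be spin, and let $g_0$ be AH with the round sphere as conformal infinity. Then exactly one of the following holds:
\begin{enumerate}
\item[(a)] the solution of \eqref{NRF} starting at $g_0$ becomes singular in finite time;
\item[(b)] $M$ is diffeomorphic to the open ball, and $g(t)$ converges exponentially, in every $C^k$, to a complete hyperbolic metric.
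\end{enumerate}
\end{theorem}

\begin{proof}
Assume that the solution is immortal. We identify $(\Omega,b)$ with the exterior of a ball in $\HH$. Choose half-space coordinates $(x',y')$ on $\HH$. Then $\Omega$ contains $\{y'<r\}$ for some $r>0$. We have $y\leq Cy'$ on $\Omega$, and the two functions are comparable where $x'$ is bounded and $y'<r$. Thus $\kappa=y'^{-1/2}\varphi$ is a $\hn$-parallel tuple for $b$ on all of $\Omega$, with $|\kappa|\leq Cy^{-1/2}$.

Repeat the derivation of \eqref{Et}, \eqref{Erec} and \eqref{hardy} with this $\kappa$, and with $d\chi_j$ supported in $1/j\leq y\leq2/j$. By \eqref{sum}, the right side of \eqref{kappa} improves to $C(y^\mu+2^{-j})y^{-1/2}$. The error $\eta\cB_j$ is replaced by
\[
j^n(j^{-\mu}+2^{-j})^2,
\]
which tends to $0$. It follows that $\sup_t\cE_j(t)\to0$, and that $\|\xi\|_{L^2(\Omega)}$ stays bounded.

By Proposition \ref{rigid}, for fixed $p$ the pointed manifolds $(M,g(t_j),\Phi_j(p))$ subconverge smoothly to a complete hyperbolic manifold $Y$. The charts $\Phi_j$ subconverge to an embedding $F:\Omega\to Y$ with $|F^*g_Y-b|_{11}\leq Cy^\mu$.

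Apply Lemma \ref{korn} in two half-space models with different points at infinity. The resulting isometries $\HH\to Y$ have the same boundary values on an open set, so they are equal. Call this isometry $\iota$. Then $F$ is $Cy^\mu$-close to $\iota$ in $C^{11}$ near the whole sphere at infinity.

Fix a small $\vep>0$ and define $\Xi_j:\HH\to M$ as follows. On $\{y\leq\vep\}$ it is $\Phi_j$. On the compact ball $\HH\setminus\{y<2\vep\}$ it is $\iota$ followed by the map which realizes the smooth convergence. In between we interpolate. Then
\[
\|\Xi_j^*g(t_j)-g_\HH\|_{C^{2,\alpha}_\nu}\leq C\vep^{\mu-\nu}+o(1)\qquad(j\to\infty).
\]
The pulled-back metric is complete, so $\Xi_j$ is a covering map. A point far out in the end of $M$ has exactly one preimage, so $\Xi_j$ is a diffeomorphism. Theorem \ref{stab} applies when $\vep$ is small and $j$ is large.
\end{proof}

In particular, a singularity must form if $M$ is not diffeomorphic to the ball. Theorem \ref{round} also settles the borderline case in \cite{BW}. There immortality is proved for rotationally symmetric metrics with nonpositive tangential curvature, but convergence only when this curvature is negative.

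We turn finally to arbitrary conformal infinities. The functional used below is a localized version of the volume-renormalized mass of Dahl, Kr\"oncke and McCormick \cite{DKM}. The monotonicity of renormalized volume along the flow appears in \cite{BMW,HJS}. The new ingredient is the lower bound for this functional which Theorem \ref{collar} provides.

\begin{theorem}\label{general}
Let $M^n$, $n\geq3$, be spin, and let $g(t)$ be an immortal solution of \eqref{NRF} whose initial metric is AH with conformal infinity $[\hat g]$. For any $s_i\to\infty$, the flows $g(s_i+s)$, $|s|\leq1$, based in the collar, subconverge as in {\rm(F3)} to a limit $\mathcal X$ with the following properties.
\begin{enumerate}
\item[(a)] The singular set has parabolic codimension at least four, and $\Rc=-(n-1)g$ on the regular part.
\item[(b)] The regular part of each time slice is connected and contains a copy of $\Omega$ on which $|g_\infty-b|_4\leq Cy^\mu$. In particular, it has an AH end with conformal infinity $[\hat g]$. The complement of this end has finite volume.
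\end{enumerate}
If the curvature of $g(t)$ is uniformly bounded, then the convergence is smooth and the limit is a complete Einstein manifold.
\end{theorem}

\begin{proof}
Identify $\Omega$ with its image under $\Phi_t$, and write $g=b+h$ there. Let $Z$ be a smooth concave function with $Z(r)=r$ for $r\leq\frac12$ and $Z(r)=1$ for $r\geq2$. For large $t$ put
\[
u_t=Z(e^{\sigma t}y^{n-1}),\qquad\sigma=\min(\omega,1),
\]
and extend $u_t$ by $1$ to the rest of $M$. For a weight $u$ of this form, define
\[
\cV(u)=2(n-1)\Big(\Vol_g(M\setminus\Omega)+\int_\Omega u\,(dv_g-dv_b)\Big)-\int_\Omega\langle\Div h-d\tr h,du\rangle\,dv_b .
\]
The operators in the last term are those of $b$. Since $u=O(y^{n-1})$ and $h=O(y^\nu)$, all integrals converge and there are no boundary terms at infinity. The error terms below are bounded by a multiple of
\[
\int_{\{e^{\sigma t}y^{n-1}\leq3\}}u_t\,(w^2+y^n)\,dv_b\leq C\big(e^{-\sigma t/(n-1)}+e^{(\sigma-2\omega)t}\big)\leq Ce^{-ct}.
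\]

We record how $\cV$ depends on the weight, the metric and the chart. The linearization of scalar curvature and \eqref{ref} give
\[
\Div\Div h-\Delta\tr h+(n-1)\tr h=S+O(w^2+y^n).
\]
Hence, for two weights $u$ and $u'$,
\begin{equation}\label{weight}
\cV(u)-\cV(u')=\int_\Omega(u-u')\big(S+O(w^2+y^n)\big)\,dv_b .
\end{equation}
On each interval $(t_j,t_{j+1})$ we have $\partial_th=-2E$. The contracted Bianchi identity gives $\partial_t(\Div h-d\tr h)=dS+O(w^2)$. Therefore
\begin{equation}\label{dV}
\frac d{dt}\cV(u_t)=\int_MS\,\big(\partial_tu_t+\Delta_bu_t-2(n-1)u_t\big)\,dv_g+O(e^{-ct}).
\end{equation}

At time $t_{j+1}$ the chart changes by $\exp X$, where $X=X_j$. The volume terms in $\cV$ then change by $-2(n-1)\int\langle X,\nabla u_t\rangle+O(e^{-ct})$. The tensor $h$ changes by $\mathcal L_Xb+O(w^2)$, and
\[
(\Div-d\tr)\mathcal L_Xb=2\Rc_b(X,\cdot)-d^*dX^\flat .
\]
The coexact term integrates to zero against $du_t$. The Ricci term cancels the change in volume up to $O(e^{-ct})$. So the jumps of $\cV(u_t)$ are summable.

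Next we treat the negative part $S_-$. By \eqref{scal}, $S_-\leq Ce^{-2(n-1)t}$. On $\Omega$ we also have $|S|\leq Cy^\nu$, so $S_-\leq Ce^{-(n-1)t}y^{\nu/2}$ there. Thus
\[
\int_\Omega u_tS_-\leq Ce^{-ct},\qquad\int_{M\setminus\Omega}S_-\leq Ce^{-ct}\Vol_g(M\setminus\Omega).
\]
Apply \eqref{weight} with $u=u_t$ and with $u'$ the weight at one fixed earlier time. Since $0\leq u-u'\leq u_t$, we obtain
\begin{equation}\label{lower}
\cV(u_t)\geq2(n-1)\Vol_g(M\setminus\Omega)-C .
\end{equation}

The function $Z$ is concave and $\Delta_by^{n-1}=O(y^{n+1})$. So for large $t$, the factor multiplying $S$ in \eqref{dV} lies between $-Cu_t$ and $-u_t$. It follows that
\[
\frac d{dt}\cV(u_t)\leq-\int_Mu_t|S|\,dv_g+Ce^{-ct}\big(1+\Vol_g(M\setminus\Omega)\big).
\]
By \eqref{lower} and Gronwall's inequality,
\begin{equation}\label{finite}
\sup_t\Vol_{g(t)}(M\setminus\Omega)<\infty,\qquad\int^\infty\!\!\int_Mu_t|S|\,dv_g\,dt<\infty .
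\end{equation}

Finally, apply (F3) to $g(s_i+s)$ with the embeddings $\Phi_{s_i-1}$ of $\Omega$. Property (b) follows from \eqref{sum} and \eqref{finite}. The distance from the base point to $\{u_t<1\}$ tends to infinity. So \eqref{finite} and Fatou's lemma show that $S=0$ on the regular part of the limit. Then $E=0$ there by the evolution equation \eqref{scal}, which proves (a). If the curvature is uniformly bounded, the last assertion follows from Hamilton's compactness theorem, since \eqref{sum} bounds the injectivity radius at the base point from below.
\end{proof}

Two questions remain open here. We do not know whether the spin hypothesis can be removed. Nor do we show that the limit in Theorem \ref{general} is independent of the sequence of times.

\end{document}
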